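\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\NL}{\mathrm{NL}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ov}{\overline}

\title{Heights and Finiteness of Noether-Lefschetz Points\\ for Surface Degenerations}
\author{Claude}
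\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $g : X \to S$ be a smooth projective family of surfaces over a curve, defined over a number field and with full orthogonal monodromy. If $g$ has a non-zero monodromy logarithm $N$ at infinity, we bound the height of a point $s$ polynomially in its degree whenever the Picard rank jumps at $s$ by $\max\{1, 3 - \rk N^2\}$. For $N^2 = 0$, a theorem of Urbanik required a jump of $\rk N + 1$. In the other direction, we show that if $p_g \geq 2$ then the number of jumping points of height at most $H$, of all degrees together, is at most polynomial in $H$. Comparing exponents, we obtain finiteness theorems for surfaces of higher geometric genus, such as the following:
\begin{quote}
A one-parameter family over $\ov{\Q}$ of surfaces of degree at least $30$ in $\PP^3$, with full monodromy and a tropically smooth degeneration, has only finitely many fibres of Picard rank greater than one.
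\end{quote}
Every degree $\geq 5$ is covered under a condition on leading coefficients. The proofs combine the arithmetic Hodge index theorem on $p$-power level covers with relative Hodge-Tate theory.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

\subsubsection{Picard Rank Jumps and Galois Orbits}

Let $g : X \to S$ be a smooth projective family of surfaces over a curve, defined over a number field $K \subset \C$. A rational cohomology class on a fibre must satisfy $p_g$ conditions in order to be algebraic. When the monodromy is large, the Zilber-Pink conjecture \cite{BKU} therefore predicts that only finitely many fibres have Picard rank at least $j$ more than the generic one, provided that $j p_g \geq 2$. For $p_g \geq 2$ this says that the entire Noether-Lefschetz locus should be finite.

Urbanik \cite{U26} studied this problem for families which degenerate with a non-zero monodromy logarithm $N$. Writing $\theta$ for a logarithmic Weil height, he proved the Galois orbit bound
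\begin{equation}
\label{shape}
\theta(s) \ll [K(s) : K]^{O(1)}
\end{equation}
at points where the rank jumps by $2$ if $N^2 \neq 0$, and by $\rk N + 1$ if $N^2 = 0$. For K3 surfaces he deduced that these points are finite in number.

\subsubsection{From Height Bounds to Finiteness}

That deduction passes through the Kuga-Satake construction and the estimates of Masser and W\"ustholz. Neither is available for a general surface with $p_g \geq 2$, and for such surfaces (\ref{shape}) gives finiteness only in bounded degree. We supply a substitute, namely an inequality opposite to (\ref{shape}): the height of a Noether-Lefschetz point grows at least like a fixed power of its degree. Finiteness then becomes a question about two exponents, so we also need a form of (\ref{shape}) whose exponent is explicit and can be smaller than $1$.

\subsection{Results}

Let $S$ be a smooth geometrically connected curve over $K$ with completion $\ov{S}$ and generic point $\eta$. We let $V \subset H^2(X_s, \Q)$ be the orthogonal complement of $\NS(X_{\ov\eta})$ for the cup product $Q$, and set $n = \dim V$. \emph{We assume throughout that $n \geq 3$ and that $g$ has full monodromy}, meaning that the Zariski closure of the image of $\pi_1(S(\C))$ contains $\SO(V)$. Set
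\[ \NL_j = \{ s \in S(\C) : \rk \NS(X_s) \geq \rk \NS(X_{\ov\eta}) + j \}, \qquad \NL = \NL_1 . \]
These sets lie in $S(\ov K)$, since any other complex point is a geometric generic point. We fix a Weil height $\theta \geq 0$ on $\ov S$ attached to a divisor of positive degree. When a point $s_0 \in (\ov S \setminus S)(K)$ is given, $N$ denotes the logarithm of a unipotent power of the local monodromy at $s_0$.

\begin{thm}
\label{heightthm}
Suppose that $N \neq 0$, and let $j = \max\{1, 3 - \rk N^2\}$. Then
\[ \theta(s) \ll [K(s) : K]^{3n} \qquad \text{for all } s \in \NL_j . \]
\end{thm}

Thus a jump of $3$ suffices for every degeneration. The next result requires no degeneration and places no bound on the degree of the points counted.

\begin{thm}
\label{countthm}
Suppose that $p_g \geq 2$. Then for every $\ep > 0$ and $H \geq 1$,
\[ \# \{ s \in \NL : \theta(s) \leq H \} \ll_{\ep} H^{\frac{n-2}{2p_g - 3} + \ep} . \]
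\end{thm}

\begin{rem}
No polynomial bound holds in general for $p_g = 1$. For the Kummer surfaces of $E \times E$, the CM points of conductor $2^i$ in a fixed imaginary quadratic field number $\gg 2^i$ and have height $O(i)$.
\end{rem}

Call a prime $p$ \emph{admissible} if it is odd and does not divide the discriminant of the integral lattice in $V$. Let $z$ be a uniformizer at $s_0$, and let $P$ be the image of the absolute Galois group of $K((z))$ acting on $V \otimes \Q_p(1)$. This $p$-adic Lie group can be thought of as the Galois group of the limit motive at $s_0$.

\begin{thm}
\label{finitethm}
Suppose that $p_g \geq 2$ and $N \neq 0$, and that for some admissible prime one has
\[ \dim P \cdot \left( \frac{1}{2p_g - 3} + \frac{1}{n-1} \right) \leq 1 . \]
Then $\NL$ is finite.
\end{thm}

This hypothesis can be checked for the standard maximal degenerations of hypersurfaces. Consider a family $\sum_{\alpha} f_\alpha x^\alpha = 0$ of smooth surfaces of degree $\delta$ in $\PP^3$, where $x^\alpha$ runs over all monomials of degree $\delta$ and $f_\alpha \in K(S)^\times$. It is \emph{tropically smooth at $s_0$} if the lower convex hull of the function $\alpha \mapsto \operatorname{ord}_{s_0} f_\alpha$ induces a unimodular triangulation of the simplex of exponents. Let $\kappa$ be the rank of the subgroup of $K^\times$ generated by the leading coefficients of the $f_\alpha$ with respect to $z$.

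\begin{thm}
\label{tropthm}
Let $g$ be a family of surfaces of degree $\delta$ in $\PP^3$ which has full monodromy on primitive cohomology and is tropically smooth at $s_0$. If $4\kappa \leq 6 \binom{\delta - 1}{3} - 21$, then only finitely many complex fibres of $g$ have Picard rank greater than one. In particular this holds:
\begin{itemize}
\item[-] whenever $\delta \geq 30$; and
\item[-] whenever $\delta \geq 5$ and the leading coefficients are roots of unity.
\end{itemize}
\end{thm}

The bound $\delta \geq 5$ is sharp, since a non-isotrivial family of quartics has infinitely many jumping points. The theorem applies to many families over $\Q$. For $\alpha = (\alpha_0, \dots, \alpha_3)$ set $\nu(\alpha) = \sum_{1 \leq i \leq i' \leq 3} (\alpha_i + \cdots + \alpha_{i'})^2$.

\begin{cor}
\label{examplecor}
Let $\delta \geq 5$. For every tuple $(\lambda_\alpha)$ of algebraic numbers outside a proper Zariski closed set, only finitely many smooth surfaces
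\[ \sum_\alpha z^{\nu(\alpha)} (1 + \lambda_\alpha z) \, x^\alpha = 0, \qquad z \in \C^\times, \]
have Picard rank greater than one.
\end{cor}

For large jumps one can replace the hypothesis on $P$ with a purely Hodge-theoretic one. We record the extreme case.

\begin{thm}
\label{maxthm}
Suppose that $\rk N^2 = p_g \geq 4$. Then only finitely many fibres of $g$ have maximal Picard rank $h^{1,1}$.
\end{thm}

\begin{rem}
We do not prove the full conjecture that $\NL$ is finite whenever $p_g \geq 2$. When $P$ is large our two exponents do not meet, and when $N = 0$ we have no upper bound on heights. For K3 surfaces, Theorem \ref{heightthm} gives the same thresholds as \cite{U26}.
\end{rem}

\subsection{Techniques}

A point $s \in \NL_j$ lifts, without increase in degree, to the cover of $S$ which parameterizes $j$ cohomology classes modulo $p^r$. We apply the arithmetic Hodge index theorem on such covers in two ways.

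For the upper bound we show that the lift of $s$ can approach only a small proportion of the points above $s_0$, as in Runge's method. Since the covers are $p$-group covers, the local error terms grow only linearly in $r$. The resulting exponent is the ratio of the dimension to the codimension of an orbit of $P$ (Proposition \ref{upper}).

For the lower bound we use that an algebraic class lies in the middle summand of the Hodge-Tate decomposition. This decomposition is not an analytic function of the point, but it varies analytically up to one parameter. Eliminating that parameter gives an analytic family of varieties of codimension at least $2p_g - 1$ which contain the algebraic classes. From their Chow forms we build a function on a Berkovich curve which equals $1$ at all lifted Noether-Lefschetz points and has small Dirichlet energy (Proposition \ref{energy}). This forces the points to cluster $p$-adically, which is impossible if they are numerous and of small height.

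\subsection{Relation to Other Work}

The closest work is \cite{U26}, which uses the $G$-function method of Andr\'e and Bombieri \cite{An}. Theorem \ref{heightthm} improves \cite[Thm. 1.2]{U26} from a jump of $\rk N + 1$ to a jump of $3$. Its other two cases have precedents, with unspecified exponents. The case $\rk N^2 = 1$ is contained in \cite[Thm. 1.1]{U26}, which assumes less about the monodromy. The case $\rk N^2 \geq 2$ is a variant of the height theorem of \cite{U25}, which treats CM summands when there are two independent vanishing cycles, under the Hodge conjecture for endomorphisms. The finiteness theorems of both papers concern abelian motives. So do the recent preprints \cite{OAI} and \cite{Pap} on curves in $\mathcal{A}_2$ and $Y(1)^3$, which need no degeneration.

For arbitrary families, finiteness in bounded degree follows from Cadoret-Tamagawa \cite{CT}. Maulik-Poonen \cite{MP} showed that jumping loci are $p$-adically nowhere dense under good reduction, and Baldi-Binyamini-Urbanik \cite{BBU} showed that algebraic Hodge generic points are dense.

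Several of our tools have a history. Runge's method on covers is developed in \cite{Le} and \cite{BP}, and its interpretation through N\'eron-Tate heights goes back to Bombieri \cite{Bo}. Level covers are used to count points in \cite{ELV}. Perturbing a metric by a test function is the variational idea of Szpiro-Ullmo-Zhang \cite{SUZ}. Our infinite-level construction is modelled on Scholze's Hodge-Tate period map and on Pan's analysis \cite{Pan} of its relation to the Higgs field.

\subsection{Conventions}

We write $q = p_g$ and $b = n - 2q$. Since $\NL_j$ is empty for $j > b$, we assume $1 \leq j \leq b$. We set
\[ m_j = jn - \binom{j+1}{2}, \qquad \sigma_j = j(n-j) - \binom{\min\{j, n-j\} + 1}{2}, \qquad \tau_j = j(b-j) + 2 . \]
Implied constants, and constants called $C$, may depend on the family, $p$, $j$ and $\ep$. They never depend on the point $s$, the level $r$ or the bound $H$. A sum $\sum_v$ runs over the places of a sufficiently large number field $K'$, with weights $[K'_v : \Q_v]/[K' : \Q]$. At finite places we use Berkovich spaces and their potential theory \cite{Th}. At all places the Laplacian is normalized by $\Delta \log |f| = \delta_{\operatorname{div} f}$.

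\section{Adelic Geometry of Level Covers}

\subsection{Level Covers}
\label{levelsec}

Fix an admissible prime $p$. Let $\V \subset R^2 g_* \Z_p(1)/\text{torsion}$ be the orthogonal complement of the generic N\'eron-Severi group. Its fibre $\Lambda$ is a unimodular quadratic $\Z_p$-lattice. Write $\Gamma(r)$ for the kernel of $\SO(\Lambda) \to \SO(\Lambda/p^r)$.

Since $\SO(V)$ is semisimple, full monodromy implies that the geometric monodromy group contains $\Gamma := \Gamma(r_0)$ for some $r_0 \geq 2$. Our statements are unaffected by enlarging $K$, shrinking $S$, or passing to a finite \'etale cover. We may therefore assume that the arithmetic and geometric monodromy groups both equal $\Gamma$. All local monodromies are then unipotent.

If $s \in \NL_j$, the divisor classes span a saturated sublattice of $\V_s$ of rank at least $j$. The group $\Gal(\ov K/K(s))$ acts on it through a finite group of matrices congruent to $1$ modulo $p$, hence trivially. We choose a direct summand $L_s \subset \V_s$ of rank $j$ in this sublattice.

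Fix $s_0 \in \ov S(K)$, arbitrary if no degeneration is under discussion. By Riemann-Roch there is a map $t : \ov S \to \PP^1$, of some degree $e_0$, whose only zero is $s_0$. We shrink $S$ so that it is finite \'etale over an open subset of $\mathbb{G}_m$. Changing $1 + \theta$ by a bounded factor, we may assume that $\theta(s)$ is the absolute logarithmic height of $t(s)$.

For $r \geq r_0$ let $S_r \to \ov S$ be the smooth projective Galois cover with group $\Gamma/\Gamma(r)$. A transitive $\Gamma/\Gamma(r)$-set $\mathcal X$ defines a geometrically connected intermediate cover $Y_{\mathcal X}$ over $K$. We write $\pi$ for the map from any of these curves to $\PP^1$, and $e_y$ for its ramification index at $y$. A \emph{frame} in a $\Z_p$-lattice is a tuple which is linearly independent modulo $p$.

\begin{lem}
\label{orbits}
Let $x \in \Lambda^j$ be a frame, and let $\mathcal X$ be its $\Gamma$-orbit modulo $p^r$.
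\begin{itemize}
\item[(1)] We have $\#\mathcal X = p^{(r - r_0) m_j}$. The orbit of the span of $x$ modulo $p^r$ has $\gg p^{r \sigma_j}$ elements.
\item[(2)] If $T \in \Gamma \setminus \{1\}$, the proportion of elements of $\mathcal X$ fixed by $T$ tends to $0$ as $r \to \infty$, uniformly in $x$.
\item[(3)] If $\dim (\operatorname{Lie} P) \cdot x \leq a$, the $P$-orbit of $x$ modulo $p^r$ has $\ll p^{ra}$ elements, uniformly in $x$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The lifts of a frame from level $p^l$ to level $p^{l+1}$ with a given Gram matrix form a torsor under
\[ \{ w \in (\Lambda/p)^j : Q(w_i, x_{i'}) + Q(x_i, w_{i'}) = 0 \text{ for all } i, i' \} . \]
This space has dimension $m_j$ and equals $\mathfrak{so}(\Lambda/p) \cdot x$. Hence $\Gamma(l)$ permutes the lifts transitively, which gives the first claim. A submodule has at most $p^{r j^2}$ bases, so the orbit of the span has $\gg p^{r(m_j - j^2)}$ elements. Applying this also to the orthogonal complement gives the second claim.

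(2) There is a non-zero $w \in \Lambda$ such that $Q(w, \cdot)$ vanishes modulo $p^r$ on all vectors fixed by $T$ modulo $p^r$. For primitive $x_1$, let $f_r(x_1)$ be the Haar measure of $\{ \gamma \in \Gamma : p^r \mid Q(w, \gamma x_1) \}$. The $f_r$ are continuous functions on a compact set. They decrease to $0$, because $Q(w, \gamma x_1)$ is a non-zero regular function on the connected group $\SO(V)$. By Dini's theorem the convergence is uniform.

(3) Choose a small Lie lattice $\mathfrak p \subset \operatorname{Lie} P \cap p \operatorname{End}(\Lambda)$, so that $\exp$ is a measure-preserving bijection onto an open subgroup of $P$. The annihilator $\mathfrak p_x$ of $x$ is saturated of corank at most $a$. The set $\exp(\mathfrak p_x + p^r \mathfrak p)$ fixes $x$ modulo $p^r$ and has relative measure at least $p^{-ra}$.
\end{proof}

\subsection{Adelic Disks}

Given $y \in Y_{\mathcal X}(\ov K)$ above $s$ and radii $\rho_v$, let $U_{y,v}$ be the connected component containing $y$ of the $v$-analytic region $|t - t(s)|_v < \rho_v$.

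\begin{lem}
\label{disks}
Let $s \in S(\ov K) \cup \{ s_0 \}$ and $r \geq r_0$. There are radii $0 < \rho_v \leq 1$, almost all equal to $1$, such that
\[ \sum_v \log (1/\rho_v) \ll \theta(s) + r \]
and such that, for every $\mathcal X$ and every $y \in Y_{\mathcal X}(\ov K)$ above $s$, the set $U_{y,v}$ contains no other point of $\pi^{-1}(t(s))$. The radius $\rho_v$ depends only on the place of $K(s)$ below $v$, and it is independent of $r$ for $v \nmid p$.
\end{lem}

\begin{proof}
We first treat $\ov S$ itself. Write $K(S) = K(t, u)$ with $u$ integral over $K[t]$, and shrink $S$ so that the discriminant $\mathfrak d(t)$ of $u$ has no zeros on $S$. Let $s \in S(\ov K)$. At a finite place, Hensel's lemma expands $u$ as a series in $t - t(s)$ on the disk of radius
\[ c_v \, |\mathfrak d(t(s))|_v^2 \, \max\{1, |t(s)|_v\}^{-C}, \]
where $c_v = 1$ for almost all $v$. We take the minimum of this number, of $1$, and of the distance from $t(s)$ to $t(\ov S \setminus S)$. At infinite places the last two conditions suffice. These radii satisfy $\sum_v \log(1/\rho_v) \ll \theta(s) + 1$. For $s = s_0$ we use Eisenstein's theorem on the expansion of $u$ in $t^{1/e_0}$ instead. In both cases the component containing $s$ is an open disk $U$, and $S_r$ is unramified over $U \setminus \{ s \}$.

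It remains to treat $S_r$, since the required property passes to quotients. At infinite places there is nothing more to do. At a finite place, let $\Gamma'$ and $I$ be the stabilizers of $U_{y,v}$ and of $y$ in the $p$-group $\Gamma/\Gamma(r)$. We must arrange that $I = \Gamma'$. If this fails, then $I$ lies in a normal subgroup of $\Gamma'$ of index $p$, which defines a connected unramified $\Z/p$-cover of $U$.

On each closed subdisk around $s$, this cover is obtained by extracting a $p$-th root of a unit $f$ with $f(s) = 1$. We have $|f - 1| < 1$, and so $|f - 1| < |p|_v^2$ on the disk whose radius is $|p|_v^2$ times as large. There the binomial series splits the cover. For $v \nmid p$ this is a contradiction. For $v \mid p$ it shows that multiplying the radius of $U$ by $|p|_v^2$ strictly decreases $\Gamma'$. This can happen at most $r n^2$ times.
\end{proof}

The separation property persists when the radii are decreased. At finite places we always take them in the value group of $\ov{K_v}$.

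\subsection{Intersection Numbers}

Let $Y = Y_{\mathcal X}$. We use integrable adelic divisors $\ov D = (D, (G_v)_v)$ on $Y_{K'}$, and real linear combinations of them, as in \cite{YZ}. Here $G_v$ is a Green function for $D$, with curvature $c_1(\ov D)_v = \delta_D + \Delta G_v$. The intersection pairing is symmetric and vanishes on principal divisors $(\operatorname{div} f, -\log|f|)$. When $D$ and $D'$ have disjoint supports it is given by
\begin{equation}
\label{pairing}
\ov D \cdot \ov{D'} = \sum_v \Big( G_v(D') + \int G'_v \, c_1(\ov D)_v \Big) .
\end{equation}

The Hodge index theorem of Faltings and Hriljac, in the adelic form of \cite{YZ}, states that $\ov D^2 \leq 0$ whenever $\deg D = 0$. Set $\ov A = \pi^*([\infty], \log^+|t|)$, so that $\ov A^2 = 0$. Applying the theorem to $\ov D - (\deg D/\deg \pi) \ov A$, we find that every $\ov D$ satisfies
\begin{equation}
\label{hodge}
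\ov D^2 \leq \frac{2 \deg D}{\deg \pi} \; \ov D \cdot \ov A .
\end{equation}

For $y$ and $\rho_v$ as in Lemma \ref{disks}, set $\ov D_y = (e_y [y], (G_{y,v})_v)$, where
\[ G_{y,v} = \log \frac{\rho_v}{|t - t(s)|_v} \ \text{ on } U_{y,v}, \qquad G_{y,v} = 0 \ \text{ elsewhere.} \]
Its curvature is a positive measure of mass $e_y$ on the boundary of $U_{y,v}$. For almost all $v$ the set $U_{y,v}$ is a residue disk of a smooth model, so $\ov D_y$ is an integrable adelic divisor.

\begin{lem}
\label{numbers}
The following hold.
\begin{itemize}
\item[(1)] If $y \neq y'$ then $\ov D_y \cdot \ov D_{y'} \geq \sum_v G_{y,v}(y') \geq 0$.
\item[(2)] We have $\ov D_y^2 = -e_y \sum_v \log(1/\rho_v)$.
\item[(3)] We have $\ov D_y \cdot \ov A \leq \theta(s) + 1$ if $s \neq s_0$, and $\ov D_y \cdot \ov A = 0$ if $s = s_0$.
\end{itemize}
\end{lem}

\begin{proof}
Parts (1) and (3) follow directly from (\ref{pairing}). For (2), let
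\[ \ov B = \pi^*\big([t(s)], \log^+ (\rho_v/|t - t(s)|_v)\big) . \]
The divisor underlying $\ov B - \ov D_y$ avoids $U_{y,v}$, and its Green function vanishes on the closure of $U_{y,v}$. Hence $\ov D_y^2 = \ov D_y \cdot \ov B$. Now $\ov B$ is linearly equivalent to $\pi^*([\infty], \log \max\{ \rho_v, |t - t(s)|_v \})$, and (\ref{pairing}) gives the result.
\end{proof}

\subsection{$p$-adic Test Functions}
\label{testsec}

In this subsection we assume $q \geq 2$ and $p > 4n^4$. We fix a place $v_0 \mid p$ of $K$ and work over $\C_p$. Set $W = \Lambda^j$ and $S_\infty = \varprojlim S_r^{\an}$. A geometric point $\zeta$ of $S_\infty$ takes values in a complete algebraically closed field $C_\zeta$. If $\zeta$ lies above $s \in S$, it identifies $\V_s^j$ with $W$.

Recall that the Chow form of an effective cycle $Z \subset \PP(W \otimes C_\zeta)$ of codimension $c$ and degree $k$ is a non-zero polynomial in $c$ vectors, of total degree $ck$. It transforms under $\mathrm{GL}_c$ by $\det^k$, and it vanishes exactly when the vectors are dependent or their span meets $Z$. We write $\widehat Z$ for the affine cone over the support of $Z$, and $\| \cdot \|$ for Gauss norms. The following is proved in Appendix \ref{HTsec}.

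\begin{prop}
\label{chow}
There are integers $c \geq 2jq - 1$ and $1 \leq k \leq jq$, a line bundle $\mathcal L$ on $\ov S$, and a $\Gamma$-equivariant family of $\mathcal L$-valued polynomials $\Phi_\zeta$ on $W^c$ with the following properties.
\begin{itemize}
\item[(1)] Each $\Phi_\zeta$ is a Chow form of a non-zero effective cycle $Z_\zeta$ of codimension $c$ and degree $k$.
\item[(2)] If $\zeta$ lies above $s \in \NL_j$, then $L_s^j \subset \widehat Z_\zeta$.
\item[(3)] Locally on $S_r^{\an}$, for each $r \geq r_0$, there is a polynomial $\Phi'$ whose coefficients are analytic sections of $\mathcal L$ and which satisfies $\| \Phi - \Phi' \| \leq p^{1-r} \| \Phi \|$.
\end{itemize}
\end{prop}

Fix $r \geq r_0$ and set $r' = ckr + 2$. For $i \in \{ r-1, r \}$, a primitive vector $x \in W$, and a frame $\mathbf w = (w_1, \dots, w_c)$ in $W$, define functions of $\zeta$ by
\begin{align*}
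u_{\mathbf w, i} &= \log \big( \| \Phi(w_1 + p^i T_1, \dots, w_c + p^i T_c) \| / \| \Phi \| \big), \\
\psi_{x,i} &= \log \big( \| \Phi(x + p^i T_1, T_2, \dots, T_c) \| / \| \Phi \| \big), \\
\phi_x &= \min \big\{ 1, \, (\psi_{x,r-1} - \psi_{x,r})/\log p \big\},
\end{align*}
where the $T_l$ are vectors of variables. These functions depend only on $x$ and $\mathbf w$ modulo $p^r$, so they descend to $S_r^{\an}$. The function $u_{\mathbf w, i}$ depends only on the $\Z_p$-span of $\mathbf w$. We have $0 \leq \phi_x \leq 1$, and $u_{\mathbf w,i}$ and $\psi_{x,i}$ take values in $[-ckr \log p, 0]$.

On $S_{r'}^{\an}$ we may therefore compute all of these functions using $\Phi'$ in place of $\Phi$. It follows that each $u = u_{\mathbf w,i}$ or $u = \psi_{x,i}$ is piecewise linear with integer slopes on $S_{r'}^{\an}$, and satisfies $\Delta u \geq -\omega$. Here $\omega$ is given in local trivializations of $\mathcal L$ by $\Delta \log \| \Phi \|$. By Proposition \ref{chow}(3) at level $r_0$, it is the pullback of a fixed positive measure on $\ov S^{\an}$, supported on finitely many points of type 2.

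For a piecewise linear function $f$ on a cover of $\ov S^{\an}$, let $\mathcal E(f)$ be $\int |df|^2 = -\int f \Delta f$ divided by the degree of the cover. This is unchanged by pullback. Writing $-u \Delta u = -u (\Delta u + \omega) + u \omega$, we get
\begin{equation}
\label{trivialenergy}
\mathcal E(u_{\mathbf w, i}) \ll r .
\end{equation}

\begin{lem}
\label{schwarz}
Suppose that $x \in \widehat Z_\zeta$, where $\zeta$ lies above $y \in S_{r'}(\C_p)$. Suppose also that $y$ lies in an open disk which $t$ maps isomorphically onto a disk of radius $\rho$, and which avoids the support of $\omega$. Then $\phi_x = 1$ at the boundary point of the disk of radius $p^{-ckr} \rho$ around $y$.
\end{lem}

\begin{proof}
The polynomial $\Phi_\zeta(x + T_1, T_2, \dots, T_c)$ has no terms of degree zero in $T_1$. Hence $\psi_{x,r-1}(y) \geq \psi_{x,r}(y) + \log p$, and $\phi_x(y) = 1$. Each $\psi_{x,i}$ is subharmonic on the disk. Along the path leading out from $y$, it is thus a convex non-decreasing function of the logarithm of the radius. Its slopes are integers and its total variation is at most $ckr \log p$, so it is constant up to radius $p^{-ckr}\rho$.
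\end{proof}

Let $B_\zeta$ be the set of primitive $x \in W$ within distance $p^{1-r}$ of some point of $\widehat Z_\zeta$.

\begin{lem}
\label{support}
If $\phi_x(\zeta) > 0$ then $x \in B_\zeta$. For $0 \leq l \leq r - 1$, the set $B_\zeta$ has relative Haar measure at most $(k p^{-c})^{r-1-l}$ in each coset of $p^l W$.
\end{lem}

\begin{proof}
Suppose that $x \notin B_\zeta$. Project $Z_\zeta$ from $x$ and reduce to the residue field of $C_\zeta$. The result is a closed subset $\widetilde Z \subset \PP^{jn-2}$ of dimension at most $jn - 1 - c$. Choose integral vectors $w_2, \dots, w_c \in W \otimes C_\zeta$ with general reductions. These reductions are independent modulo $x$, and they span a $\PP^{c-2}$ which misses $\widetilde Z$. We may also assume that substituting the $w_l$ for $T_2, \dots, T_c$ preserves the Gauss norm defining $\psi_{x,r-1}(\zeta)$.

We claim that $\Phi_\zeta(x', w_2, \dots, w_c) \neq 0$ whenever $\| x' - x \| \leq p^{1-r}$. Otherwise $\widehat Z_\zeta$ contains a non-zero vector $\lambda x' + w$, with $w$ in the span of the $w_l$. If $\| w \| > |\lambda| p^{1-r}$, its projection reduces to a point of both $\widetilde Z$ and our $\PP^{c-2}$. If $\| w \| \leq |\lambda| p^{1-r}$, dividing by $\lambda$ shows that $x \in B_\zeta$. Both are impossible, which proves the claim. A polynomial without zeros on a closed polydisk has constant absolute value there. Hence $\psi_{x,r-1}(\zeta) = \psi_{x,r}(\zeta)$, and $\phi_x(\zeta) = 0$.

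For the second assertion, take a coset $x_0 + p^l W$ with $l \leq r - 2$. The integral points of $p^{-l}(\widehat Z_\zeta - x_0)$ reduce into an affine variety of codimension $c$ and degree at most $k$. Such a variety has at most $k p^{jn - c}$ points with coordinates in $\mathbb{F}_p$. So at most a proportion $k p^{-c}$ of the cosets of $p^{l+1}W$ inside $x_0 + p^l W$ meet $B_\zeta$. Iterating gives the result.
\end{proof}

We now come to the main estimate. We write $\E_x$ and $\E_{\mathbf w}$ for Haar averages over primitive vectors and over $c$-frames in $W$.

\begin{prop}
\label{energy}
We have $\E_x \, \mathcal E(\phi_x) \ll r k^r p^{-r(c-1)}$.
\end{prop}

\begin{proof}
The finitely many functions $u_{\mathbf w,i}$, $\psi_{x,i}$ and $\phi_x$ are locally constant outside a finite graph in $S_{r'}^{\an}$. Subdivide this graph so that each function is affine on each open edge, and so that two functions which agree at a point of an open edge agree on all of it. Fix $\zeta$ above a point of an open edge, write $f'$ for the slope of $f$ there, and set $B = B_\zeta$. Since $\phi_x \geq 0$, its slope vanishes unless $\phi_x(\zeta) > 0$. By Lemma \ref{support},
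\[ (\phi_x')^2 \leq 2 \cdot \mathbf 1_B(x) \big( (\psi_{x,r-1}')^2 + (\psi_{x,r}')^2 \big) . \]
Set $\epsilon_r = k^r p^{-r(c-1)}$. Integrating over the graph and using (\ref{trivialenergy}), it suffices to prove that for $i \in \{r-1, r\}$ we have
\begin{equation}
\label{kacrice}
\E_x \big[ \mathbf 1_B(x) (\psi_{x,i}')^2 \big] \ll \epsilon_r \, \E_{\mathbf w} \big[ (u_{\mathbf w,i}')^2 \big] .
\end{equation}

Let $\beta(\mathbf w)$ be the proportion of primitive vectors in the $\Z_p$-span of $\mathbf w$ which lie in $B$. Fix $x$, and let $\mathbf w$ be a random frame with $w_1 = x$. The tuple $(w_2, \dots, w_c)$ then has density at most $2$ with respect to Haar measure. We make two observations.
\begin{itemize}
\item[-] With probability at least $1/2$ we have $u_{\mathbf w,i}(\zeta) = \psi_{x,i}(\zeta)$. Indeed, rescale $\Phi_\zeta(x + p^i T_1, T_2, \dots, T_c)$ to have norm one and reduce it. Equality holds as soon as the reduction stays non-zero after substituting $w_2, \dots, w_c$ for $T_2, \dots, T_c$. By the Schwartz-Zippel lemma this fails with probability at most $2ck/p \leq 1/2$.

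\item[-] With probability at least $3/4$ we have $\beta(\mathbf w) \leq C \epsilon_r$. To see this, consider a random primitive combination $\sum_h \lambda_h w_h$. The coefficients $\lambda_2, \dots, \lambda_c$ are all divisible by $p^l$ with probability $\ll p^{-l(c-1)}$. If the coefficients are fixed and $l$ is the least valuation of $\lambda_2, \dots, \lambda_c$, then the combination has bounded density on $\lambda_1 x + p^l W$. By Lemma \ref{support}, the mean of $\beta(\mathbf w)$ is therefore
\[ \ll \sum_{l=0}^{r-1} p^{-l(c-1)} (k p^{-c})^{r-1-l} \ll \epsilon_r , \]
and Markov's inequality applies.
\end{itemize}
Both events occur with probability at least $1/4$, and the first implies that $u_{\mathbf w,i}' = \psi_{x,i}'$. The left side of (\ref{kacrice}) is thus at most
\[ 4 \, \E_{\mathbf w} \big[ \mathbf 1_B(w_1) \, \mathbf 1_{\beta(\mathbf w) \leq C \epsilon_r} \, (u_{\mathbf w,i}')^2 \big] . \]
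The last two factors depend only on the span of $\mathbf w$. Averaging over $\mathrm{GL}_c(\Z_p)$ replaces the first factor by $\beta(\mathbf w)$, and (\ref{kacrice}) follows.
\end{proof}

\section{Application to Surface Degenerations}

\subsection{Height Bounds}

\begin{prop}
\label{upper}
Suppose that $N \neq 0$, and that $\dim (\operatorname{Lie} P) \cdot x \leq a < m_j$ for all $x \in \Lambda^j$. Then every $s \in \NL_j$ of degree $d = [K(s) : K]$ satisfies
\[ \theta(s) \ll d^{\,a/(m_j - a)} \log 2d . \]
\end{prop}

\begin{proof}
Choose a basis of $L_s$. Let $\mathcal X$ be its orbit modulo $p^r$, with $r$ to be chosen, and set $Y = Y_{\mathcal X}$ and $M = \# \mathcal X$. The basis defines a point of $Y(K(s))$ above $s$, whose conjugates over $K$ we denote by $\tilde s_1, \dots, \tilde s_d$. Call $y \in \pi^{-1}(0)$ \emph{relevant at $v$} if $U_{y,v}$ contains some $\tilde s_i$. Let $\mu$ be the sum of $e_y$ over all $y$ which are relevant at some place.

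Fix a finite set $\Sigma$ of places of $K$, independent of $s$ and $r$, which contains those above $p$ and $\infty$. We require that outside $\Sigma$ the pair $(\ov S, \ov S \setminus S)$, the map $t$ and the family $g$ have good reduction, and that the radii at $s_0$ equal $1$.

\medskip\noindent\textbf{Places in $\Sigma$:} At a given place, at most $d$ points are relevant. The places above a given place of $K$ are conjugate, so the points relevant above $\Sigma$ lie in at most $d \cdot \#\Sigma$ Galois orbits. Galois orbits in $\pi^{-1}(0)$ correspond to $P$-orbits in $\mathcal X$. The sum of the $e_y$ over a Galois orbit is $e_0$ times the size of the corresponding $P$-orbit. By Lemma \ref{orbits}(3), these points contribute at most $C_1 e_0 d p^{ra}$ to $\mu$, for some $C_1 \geq 1$.

\medskip\noindent\textbf{Places outside $\Sigma$:} Let $R$ be the completed strict henselization of $\mathcal O_K$ at such a place, and let $z$ be an integral parameter along $s_0$. By Abhyankar's lemma, the monodromy of $\V$ over $R[[z]][1/z]$ factors through the Kummer quotient $\Z_p(1)$. It is generated by the unipotent local monodromy $T \neq 1$.

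Suppose that $\tilde s_i \in U_{y,v}$. Then $z(\tilde s_i)$ has positive valuation, so the inertia group of $K(\tilde s_i)$ at $v$ has open image in $\Z_p(1)$. The $p$-adic frame defining $\tilde s_i$ is Galois invariant. It is therefore fixed by a power of $T$, and hence by $T$. Thus $\tilde s_i$ extends to a section of $Y$ over the residue disk of $s_0$, and $y$ corresponds to a fixed point of $T$ in $\mathcal X$. By Lemma \ref{orbits}(2), such points contribute at most $e_0 M/8$ to $\mu$ once $r$ exceeds a constant $r_1$.

\medskip\noindent\textbf{Conclusion:} Take the least $r > r_1$ with $C_1 d p^{ra} \leq M/8$. By Lemma \ref{orbits}(1) we have $p^{r(m_j - a)} \ll d$. Moreover $d$ and $\mu$ are both at most $(\deg \pi)/4$. Set
\[ \ov D = \sum_i \ov D_{\tilde s_i}, \qquad \ov E = \sum_{y \text{ relevant}} \ov D_y, \]
and write $\theta = \theta(s)$. Whenever $|t(\tilde s_i)|_v$ is smaller than the radius at $s_0$, the point $\tilde s_i$ lies in $U_{y,v}$ for some relevant $y$. Hence Lemmas \ref{disks} and \ref{numbers} give
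\[ \ov D \cdot \ov E \geq d(\theta - Cr), \qquad \ov D^2 \geq -Cd(\theta + r), \qquad \ov E^2 \geq -CMr . \]
Applying (\ref{hodge}) to $\ov D + \lambda \ov E$ with $\lambda \geq 1$, we obtain
\[ -Cd(\theta + r) + 2\lambda d(\theta - Cr) - C \lambda^2 M r \leq \lambda d (\theta + 1) . \]
Taking $\lambda = C + 1$ gives $\theta \ll rM/d \ll d^{\,a/(m_j - a)} \log 2d$.
\end{proof}

\subsubsection{Proof of Theorem \ref{heightthm}}

We exhibit a rational function $f$ on $(\Lambda \otimes \Q_p)^j$ which is invariant under an open subgroup of $P$ but not under $\SO(V)$.

Conjugation by $P$ scales $N$ through the cyclotomic character. Also, by the weight spectral sequence of a semistable model \cite{St} \cite{Sa}, $\operatorname{im} N^2$ is a subquotient of a Tate twist of the $H^0$ of the set of triple points. An open subgroup of $P$ therefore acts on it by scalars. Let $w, w' \in \operatorname{im} N^2$ be independent if $j = 1$, and let $w \in \operatorname{im} N^2$ be non-zero if $j = 2$. For $j = 1, 2, 3$ respectively, take
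\[ f = \frac{Q(w, x_1)}{Q(w', x_1)}, \qquad f = \frac{Q(w, x_1)}{Q(w, x_2)}, \qquad f = \frac{Q(N x_1, x_2)}{Q(N x_1, x_3)} . \]
In each case $f$ is invariant under an open subgroup of $P$, and its numerator and denominator are coprime. Since $\SO(V)$ has no characters, invariance of $f$ under $\SO(V)$ would force invariance of the numerator. But $\SO(V)$ fixes neither $w$ nor $N$.

For general $x$, the differential of $f$ thus vanishes on $(\operatorname{Lie} P) \cdot x$ but not on the larger space $\mathfrak{so}(V) \cdot x$, which has dimension $m_j$. By semicontinuity, $\dim (\operatorname{Lie} P) \cdot x \leq m_j - 1$ for all $x$. Proposition \ref{upper} now applies with exponent $m_j - 1 < 3n$. \qed

\subsection{Point Counts}

\begin{prop}
\label{lower}
Suppose that $q \geq 2$ and $\sigma_j > \tau_j$. Then for every $\ep > 0$ and $H \geq 1$,
\[ \# \{ s \in \NL_j : \theta(s) \leq H \} \ll H^{\frac{\sigma_j}{\sigma_j - \tau_j} + \ep} . \]
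\end{prop}

Since $\sigma_1 = n - 2$ and $\sigma_1 - \tau_1 = 2q - 3$, the case $j = 1$ is Theorem \ref{countthm}.

\begin{proof}
We may assume that $\ep$ is small and $H$ is large. Choose an admissible prime $p > 4n^4$ with $p^\ep \geq 2jq$, so that $r k^r \leq p^{r\ep}$. Let $r_0 \leq r \leq H$.

\medskip\noindent\textbf{Test Function Setup:} For a direct summand $L \subset \Lambda$ of rank $j$, let $\phi_L$ be the average of $\phi_x$ over all bases $x \in W$ of $L$. It depends only on $L$ modulo $p^r$. Let $\mathcal X$ be a $\Gamma$-orbit of such summands modulo $p^r$. By equivariance, the functions $\phi_L$ with $L \in \mathcal X$ define a single function $\phi$ on $Y_{\mathcal X}^{\an}$, and $\int |d\phi|^2 = \sum_{L \in \mathcal X} \mathcal E(\phi_L)$. Set
\[ I_{\mathcal X} = \int |d\phi|^2 + \int \phi \; c_1(\ov A)_{v_0} . \]
There are $\ll p^{rj(n-j)}$ summands modulo $p^r$, and frames make up at least half of $W$. We bound the first integral using the convexity of $\mathcal E$ and Proposition \ref{energy}, and the second using Lemma \ref{support}. As $c - 1 \geq 2jq - 2$, this gives
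\begin{equation}
\label{total}
\sum_{\mathcal X} I_{\mathcal X} \ll p^{rj(n-j)} \cdot r k^r p^{-r(2jq - 2)} \leq p^{r(\tau_j + \ep)} .
\end{equation}

\medskip\noindent\textbf{Points of One Type:} Say that $s \in \NL_j$ has type $\mathcal X$ if $L_s$ reduces into $\mathcal X$. Take $R \leq \#\mathcal X$ distinct points of type $\mathcal X$ and height at most $H$, and let $y_1, \dots, y_R \in Y_{\mathcal X}(\ov K)$ be the lifts defined by their lattices $L_s$. We claim that
\begin{equation}
\label{onetype}
R \ll H I_{\mathcal X} .
\end{equation}

Choose radii for these points by applying Lemma \ref{disks} at level $r'$. At places above $v_0$, shrink the disks by a constant factor so that they avoid the support of $\omega$, and then by the further factor $p^{-ckr}$. We still have $\ov D_{y_i}^2 \geq -CH$. At each place above $v_0$, the curvature of $\ov D_{y_i}$ is a unit mass at the boundary point of the disk. By Proposition \ref{chow}(2) and Lemma \ref{schwarz}, we have $\phi = 1$ at that point.

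Let $(0, \phi)$ be the adelic divisor with Green function $\phi$ at the places above $v_0$ and $0$ elsewhere. Here we take $K'$ large enough that $\phi$ is defined over its completions at these places. Let $n_0 \leq 1$ be their total weight. Applying (\ref{hodge}) to $\sum_i \ov D_{y_i} + \lambda (0, \phi)$ and using Lemma \ref{numbers}, we get
\[ -CRH + 2 n_0 \lambda R - \lambda^2 I_{\mathcal X} \leq \frac{2R}{\deg \pi} \big( R(H + 1) + \lambda I_{\mathcal X} \big) \leq 4RH + 2 \lambda I_{\mathcal X} . \]
Taking $\lambda$ to be a large constant multiple of $H$ proves (\ref{onetype}).

\medskip\noindent\textbf{Conclusion:} Take the least $r \geq r_0$ with $p^{r(\sigma_j - \tau_j - \ep)} \geq C_2 H$, where $C_2$ is a large constant. Then $r \leq H$ for large $H$. By Lemma \ref{orbits}(1) we have $\#\mathcal X \gg p^{r\sigma_j}$, so (\ref{total}) and (\ref{onetype}) rule out $R = \#\mathcal X$. Hence there are fewer than $\#\mathcal X$ points of type $\mathcal X$ and height at most $H$, and (\ref{onetype}) applies to the set of all of them. Summing over $\mathcal X$, the total number of points is
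\[ \ll H p^{r(\tau_j + \ep)} \ll H^{\sigma_j/(\sigma_j - \tau_j - \ep)} . \]
As $\ep$ was arbitrary, the result follows.
\end{proof}

\subsection{Finiteness}

\begin{cor}
\label{criterion}
In the situation of Proposition \ref{upper}, suppose that $q \geq 2$ and
\[ \frac{a}{m_j - a} + \frac{\tau_j}{\sigma_j} < 1 . \]
Then $\NL_j$ is finite.
\end{cor}

\begin{proof}
The $d$ conjugates of a point $s \in \NL_j$ all lie in $\NL_j$ and have the same height. Propositions \ref{lower} and \ref{upper} give
\[ d \ll \big( d^{\,a/(m_j - a)} \log 2d \big)^{\sigma_j/(\sigma_j - \tau_j) + \ep} . \]
For small $\ep$ the exponent of $d$ on the right is less than $1$. So $d$ is bounded, hence so is $\theta(s)$, and Northcott's theorem applies.
\end{proof}

\subsubsection{Proof of Theorem \ref{finitethm}}

Take $j = 1$ and $a = \dim P$. The hypothesis gives $a < n - 1 = m_1$ and
\[ \frac{a}{m_1 - a} \leq \frac{2q - 3}{n - 1} < \frac{2q-3}{n-2} = 1 - \frac{\tau_1}{\sigma_1} , \]
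so Corollary \ref{criterion} applies. \qed

\subsubsection{Proof of Theorem \ref{tropthm}}

\begin{lem}
\label{toric}
For a tropically smooth degeneration of degree $\delta \geq 5$, we have $N \neq 0$ and $\dim P \leq \kappa + 3$.
\end{lem}

\begin{proof}
Write $\nu_\alpha = \operatorname{ord}_{s_0} f_\alpha$. Let $R = \Z[u_\alpha^{\pm 1}]$ for indeterminates $u_\alpha$, and consider the form $F = \sum u_\alpha z^{\nu_\alpha} x^\alpha$ over $R((z))$.

\medskip\noindent\textbf{The Toric Model:} The integers $\nu_\alpha$ define a toric degeneration of $\PP^3$ over $R[[z]]$. Its special fibre is a union of copies of $\PP^3$, one for each tetrahedron of the triangulation. On each copy, the four monomials $z^{\nu_\alpha} x^\alpha$ indexed by the vertices are homogeneous coordinates, and the other monomials vanish. By unimodularity, $F$ and the $x_i \partial F/\partial x_i$ span these four coordinates over $R$. They thus have no common zero on the special fibre, and by properness none at all. So the hypersurface $F = 0$ is transverse to all torus orbits, and it is smooth over $R((z))$.

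Now set all $u_\alpha = 1$ and work over $\Q$. After extracting a root of $z$, the ambient degeneration has a toric semistable resolution \cite{KKMS}. By transversality this induces a semistable model of a blow-up of our surface (cf. \cite{HK}). The closed strata of its special fibre are disjoint unions of products of split tori with varieties $\{ 1 + T_1 + \cdots + T_i = 0 \} \subset \mathbb{G}_m^i$. They are therefore rational, and their cohomology groups are sums of powers of the cyclotomic character.

The weight spectral sequence \cite{St} \cite{Sa} now shows two things. First, $V \otimes \Q_p(1)$ has an increasing Galois-stable filtration whose successive quotients are sums of copies of $\Q_p(1)$, $\Q_p$ and $\Q_p(-1)$, in this order. Second, the limit mixed Hodge structure is of Hodge-Tate type. Since $p_g > 0$ it cannot be pure, so the monodromy around $z = 0$ has infinite order.

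\medskip\noindent\textbf{The Galois Action:} By Abhyankar's lemma, the fundamental group of $\Q[u_\alpha^{\pm 1}]((z))$ is
\[ \Big( \widehat\Z(1) \times \prod_\alpha \widehat\Z(1) \Big) \rtimes \Gal(\ov\Q/\Q) . \]
The factors $\widehat \Z(1)$ act on the roots of $z$ and of the $u_\alpha$, and the splitting comes from Puiseux series at $u_\alpha = 1$. Let $P_0$ be the image of $\Gal(\ov\Q/\Q)$ acting on $V \otimes \Q_p(1)$. Since $F = 0$ is smooth over $\Z((z))$ at $u_\alpha = 1$, Abhyankar's lemma also shows that this action is unramified outside $p$.

The Zariski closure of $P_0$ is an extension of $\mathbb{G}_m$ by a unipotent group. The abelianization of that unipotent group is a sum of copies of $\Q_p(1)$ and $\Q_p(2)$. By inflation, the multiplicity of $\Q_p(i)$ is at most $\dim H^1(\Z[1/p], \Q_p(i))$. This dimension is $1$ for $i = 1$ by Kummer theory, and $0$ for $i = 2$ by \cite{So}. The unipotent group therefore has dimension at most $1$, and $\dim P_0 \leq 2$.

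Our family is obtained by the substitution $u_\alpha \mapsto f_\alpha/z^{\nu_\alpha} \in K[[z]]^\times$. Its geometric inertia maps onto the first factor $\widehat\Z(1)$, so $N \neq 0$. Since $1 + zK[[z]]$ is divisible, adjoining roots of these units amounts to adjoining roots of the leading coefficients. Up to a finite extension, the representation defining $P$ thus becomes trivial once we adjoin the following:
\begin{itemize}
\item[-] the field cut out by $P_0$, which contains $\mu_{p^\infty}$;
\item[-] the $p$-power roots of $z$; and
\item[-] the $p$-power roots of $\kappa$ elements of $K^\times$.
\end{itemize}
Hence $\dim P \leq 2 + 1 + \kappa$.
\end{proof}

For surfaces of degree $\delta \geq 5$ we have $q = \binom{\delta-1}{3}$ and
\[ n - 1 = \delta^3 - 4\delta^2 + 6\delta - 4 \geq 6q > 3(2q - 3) . \]
By Lemma \ref{toric}, Theorem \ref{finitethm} applies as soon as $\kappa + 3 \leq \frac34 (2q - 3)$, that is, $4\kappa \leq 6q - 21$. This holds for $\kappa = 0$, because $q \geq 4$. In general $\kappa \leq \binom{\delta+3}{3} = q + 2\delta^2 + 2$, so it suffices that $2q \geq 8\delta^2 + 29$. This is true for $\delta \geq 30$. \qed

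\subsubsection{Proof of Corollary \ref{examplecor}}

The function $\nu$ induces the subdivision cut out by the planes $\alpha_i + \cdots + \alpha_{i'} \in \Z$. This is the alcove triangulation, which is unimodular. The leading coefficients all equal $1$, so it remains only to check the monodromy.

Let $\mathcal S$ be the variety of pairs $(z, \lambda)$ which define smooth surfaces. Its slice $z = 1$ carries the universal family, so the monodromy over $\mathcal S$ is Zariski dense in the orthogonal group of the primitive cohomology \cite{Be}. Over a dense Zariski open set, the projection $(z, \lambda) \mapsto \lambda$ is a topological fibration. The algebraic monodromy group of a fibre over that set is thus a normal subgroup of the orthogonal group. It is infinite by Lemma \ref{toric}, so it contains the special orthogonal group. Now apply Theorem \ref{tropthm}. \qed

\subsubsection{Proof of Theorem \ref{maxthm}}

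We must show that $\NL_b$ is finite. As $\rk N^2 = q$, the limit mixed Hodge structure on $V$ has graded pieces of types $(0,0)$, $(1,1)$ and $(2,2)$ only. Their dimensions are $q$, $b$ and $q$, and $b \geq q$. By the weight spectral sequence, the components of a semistable special fibre have $p_g = 0$, so their $H^2$ is spanned by divisor classes. An open subgroup of $P$ therefore acts on the graded pieces through powers of the cyclotomic character.

In this subgroup, the kernel of the cyclotomic character commutes with $N$ and acts trivially on the graded pieces. Grade $\mathfrak g = \mathfrak{so}(V)$ by weight, using an $\mathfrak{sl}_2$-triple containing $N$. The Lie algebra of the kernel then lies in the centralizer of $N$ in $\mathfrak g_{-2} \oplus \mathfrak g_{-4}$. Since $\operatorname{ad} N$ maps $\mathfrak g_{-2}$ onto $\mathfrak g_{-4}$, this centralizer has dimension $\dim \mathfrak g_{-2} = qb$. We may therefore take $a = qb + 1$.

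For $j = b$ we have
\[ m_b - 2a = \binom b2 - 2 \geq 4, \qquad \tau_b = 2, \qquad \sigma_b \geq qb - \frac b2 . \]
The inequality in Corollary \ref{criterion} is equivalent to $(\sigma_b - 2)(m_b - 2a) > 2a$. Its left side is at least $4qb - 2b - 8$, which exceeds $2qb + 2$ because $(q - 1) b \geq 12$. \qed

\appendix

\section{Relative Hodge-Tate Theory}
\label{HTsec}

We keep the notation of \S\ref{testsec} and set $\mathbb W = \V^j$. This local system is de Rham \cite[Thm. 8.8]{Sch}, and its monodromy around each point of $\ov S \setminus S$ is unipotent. We work on the pro-Kummer-\'etale site of $\ov S$, which has a completed structure sheaf $\widehat{\mathcal O}$ and a Hodge-Tate period sheaf $\mathcal O \C_{\log}$. The tower $(S_r)_r$ is an object of this site. Over $\C_p$ we fix a trivialization of all Tate twists.

We use the degree zero graded piece of the de Rham comparison isomorphism. This comparison is due to Scholze \cite{Sch} over $S$, and to Diao-Lan-Liu-Zhu over $\ov S$ (see \cite[\S2.3, Thm. 3.2.7, Thm. 3.2.12, \S3.4]{DLLZ}). It gives the following.
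\begin{itemize}
\item[(a)] There is a graded vector bundle $\mathcal H = \mathcal H^1 \oplus \mathcal H^0 \oplus \mathcal H^{-1}$ on $\ov S$, with pieces of ranks $jq$, $jb$ and $jq$, and with a logarithmic Higgs field $\vartheta$ of degree $-1$. There is a canonical isomorphism
\[ \iota : \mathbb W \otimes \mathcal O \C_{\log} \xrightarrow{\ \sim\ } \mathcal H \otimes \mathcal O \C_{\log} . \]
\item[(b)] Locally, after choosing a coordinate, one has $\mathcal O \C_{\log} = \widehat{\mathcal O}[\xi]$, and $\iota$ carries $\partial/\partial \xi$ to $\partial/\partial\xi + \vartheta$. In other words $\iota = \exp(-\xi \vartheta) \circ \iota_0$, where $\iota_0$ is an $\widehat{\mathcal O}$-linear isomorphism.
\item[(c)] The isomorphism $\iota$ is compatible with pullback to classical points $s$ of $S$. Above such a point, some value of $\xi$ therefore specializes $\iota$ to the Hodge-Tate decomposition of $\mathbb W_s$. This decomposition sends Galois-invariant vectors into $\mathcal H^0_s$.
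\end{itemize}

\begin{proof}[Proof of Proposition \ref{chow}]
By GAGA the Higgs bundle is algebraic. Over the generic point of $\ov S$, let $Z \subset \PP(\mathcal H)$ be the subvariety whose cone is the closure of
\[ \bigcup_\xi \exp(\xi\vartheta) \mathcal H^0 = \{ h + \xi \vartheta h : h \in \mathcal H^0, \ \xi \in \mathbb{A}^1 \} . \]
If $\vartheta$ has rank $k \geq 1$ on $\mathcal H^0$, then $Z$ is a cone over the Segre variety $\PP^1 \times \PP^{k-1}$. It has degree $k \leq jq$ and codimension $c = 2jq - 1$. If $\vartheta$ vanishes on $\mathcal H^0$, then $Z$ is linear, and we have $k = 1$ and $c = 2jq$.

Since $\ov S$ is a smooth curve, the Chow form of $Z$ extends to a nowhere vanishing form $\mathrm{Ch}$ on $\mathcal H^{\oplus c}$ with values in a line bundle $\mathcal L$. Chow varieties are closed, so every value of $\mathrm{Ch}$ is the Chow form of a cycle of codimension $c$ and degree $k$. The support of this cycle contains $\PP(\mathcal H^0)$. The unipotent group $\exp(\xi\vartheta)$ preserves $Z$ and has no characters, so it fixes $\mathrm{Ch}$.

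Define $\Phi = \mathrm{Ch} \circ \iota$. By (b) it does not involve $\xi$, so it is a polynomial on $\mathbb W^c$ with coefficients in $\mathcal L \otimes \widehat{\mathcal O}$. Evaluating it on the tower, where $\mathbb W$ is constant, gives a $\Gamma$-equivariant family $\Phi_\zeta$. Property (1) holds because $\iota_0$ is an isomorphism, and property (2) follows from (c).

For (3), fix a point of $S_r^{\an}$ with completed residue field $\mathcal K$, and trivialize $\mathcal L$ near it. Consider the values of one coefficient of $\Phi$ at the geometric points above this point. They form a Galois-stable subset of the completed algebraic closure of $\mathcal K$. By equivariance under $\Gamma(r)$, this subset has diameter at most $p^{-r} \| \Phi \|$.

A theorem of Ax \cite{Ax} states that an element whose conjugates all lie within distance $\rho$ of it is within distance $p^{p/(p-1)^2} \rho$ of $\mathcal K$. We have $p/(p-1)^2 < 1$, and the local ring has dense image in $\mathcal K$. So there is a polynomial $\Phi'$, with coefficients analytic near our point, such that $\| \Phi - \Phi' \| < p^{1-r} \| \Phi \|$ on the fibre above it. This inequality is an open condition on the compact space $S_\infty$. It therefore holds above a neighbourhood of the point.
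\end{proof}

\end{document}
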